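\documentclass[11pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cM}{\mathcal M}\newcommand{\cS}{\mathcal S}\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}
\newcommand{\bY}{\mathbf Y}\newcommand{\bZ}{\dot{\mathbf Z}}
\newcommand{\be}{\bar\eta}

\begin{document}
\title{Ginibre, complex symmetric and self-dual statistics in Lindblad operators:
A proof of the threefold way with a single jump operator}
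\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The local bulk statistics of open chaotic quantum systems are conjectured to be those of one of three Gaussian ensembles: complex Ginibre (class A), complex symmetric (class AI$^\dag$) or complex self-dual matrices (class AII$^\dag$). We prove this for a family of Lindblad operators that realises all three classes. The Hamiltonian is a deterministic $N\times N$ matrix with a regular density of states, and it may be integrable or chaotic. There is a single jump operator, drawn from Dyson's circular ensembles. It acts with a rate $N^{-1/2}\le\gamma\le N^{-\kappa}$, where $\kappa>0$ is arbitrary. The generator thus has only as many random parameters as it has eigenvalues, up to a constant factor. At every non-real bulk point its eigenvalues converge, on the scale $\gamma/N$ of their spacing, to the bulk process of the Gaussian ensemble selected by time reversal. We represent the three processes as the zeros of explicit random entire functions.
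\end{abstract}

\section{Introduction}

Random matrices are expected to describe those spectral properties of a chaotic quantum system that depend on its symmetries alone. For a closed system they lead to Dyson's three classes of level statistics. When the system is coupled to an environment, the Hamiltonian is replaced by a Lindblad operator or a quantum map, and the eigenvalues become complex. Grobe, Haake and Sommers~\cite{GHS} proposed that chaos then shows in the local statistics of the Ginibre ensemble~\cite{Ginibre}. This has been tested numerically for many Lindblad operators, see~\cite{AKMP,SRP20} and the review~\cite{SRD}.

Which other statistics can occur? Hamazaki et al.~\cite{Hamazaki} found numerically that a transposition symmetry changes the bulk statistics. They arrived at three classes, A, AI$^\dag$ and AII$^\dag$. Akemann, Ayg\"un, Kieburg and P\"a{\ss}ler~\cite{AAKP} separated the three Gaussian ensembles analytically, through averages of characteristic polynomials. They expected the resulting description to extend to physical systems with the same symmetries. Since then, the density in class AI$^\dag$~\cite{AFS}, the joint eigenvalue densities~\cite{XCR} and, from the non-linear $\sigma$-model, the pair correlations~\cite{CXLR} have been obtained. These works concern Gaussian matrices.

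Universality of the Ginibre statistics is known for matrices with independent entries \cite{TaoVu,MO,DY}, including sparse ones with a polynomially large number of non-zero entries per row~\cite{Osman}. Random Lindblad operators were introduced in~\cite{Denisov,Can}, following the random quantum maps of~\cite{BCSZ}. Analytical work on them has concentrated on the global shape of the spectrum and on the gap. We know of no proof of local universality for a Lindblad operator, in any of the three classes. The obstacle is the tensor structure. With a bounded number of jump operators the generator is an $N^2\times N^2$ matrix that contains only $O(N^2)$ random parameters.

In the present work we prove the threefold way for Lindblad operators with one unitary jump operator, in the regime of weak dissipation. No randomness and no level repulsion are required of the Hamiltonian. The rate may vanish as an arbitrarily small power of $N$, but it has to vanish.

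The proof rests on two observations. First, at weak dissipation an eigenvector lives near a resonant shell of matrix elements with almost the same Bohr frequency. This shell is so thin that a Brownian motion of the jump operator looks like isotropic Gaussian noise to \emph{all} its vectors at once. Second, in the presence of a small Gaussian component the block of the smallest singular values can be resampled. This yields the limit in all three classes without a formula for the eigenvalue density.

Several ideas are borrowed. The scheme of local law, Gaussian component and comparison is that of~\cite{EY}, and the non-Hermitian comparison follows~\cite{TaoVu}. Flows of resolvent products along characteristics were developed in~\cite{CES}. The net argument resembles the one for randomising maps in~\cite{HLSW}. Conditioning on the remaining points of a log-gas is used in~\cite{BEY}, and orthogonal expansions of characteristic polynomials in~\cite{BCG}. The closest results on matrices with a Gaussian component are~\cite{MO,Osman}. They treat class A by Schur decomposition, and the density~\eqref{sigma} below appears there.

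The paper is organised as follows. Section~\ref{sec:res} introduces the ensembles and states the main result, Theorem~\ref{main}. Section~\ref{sec:noise} analyses the noise on the resonant shell. Section~\ref{sec:ll} derives resolvent estimates down to the local scale. In Section~\ref{sec:gibbs} we take the bulk limit with a small Gaussian component, which is removed in Section~\ref{sec:comp}. Open problems are collected in Section~\ref{sec:concl}.

\section{Three classes of Lindblad operators and their bulk statistics}\label{sec:res}

\subsection{Definition of the ensembles of class A, AI$^\dag$ and AII$^\dag$}

On $\cM=\mathbb C^{N\times N}$, with scalar product $(u,v)=\Tr u^\dag v$, we consider
\begin{equation}\label{L}
\cL(\rho)=-i(H\rho-\rho H')+\gamma\,(U\rho U'^\dag-\rho),
\end{equation}
where $H$ and $H'$ are deterministic Hermitian matrices. For $H'=H$ and $U'=U$ this is the Lindblad operator with the single jump operator $\sqrt\gamma\,U$.

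\medskip\noindent{\bf Class A:} $H'=H$ is arbitrary, and $U'=U$ is drawn from the circular unitary ensemble (CUE).

\smallskip\noindent{\bf Class AI$^\dag$:} $H'=H$ is real, and $U'=U$ is drawn from the circular orthogonal ensemble (COE).

\smallskip\noindent{\bf Class AII$^\dag$:} $N$ is even, $H$ is real, and $H'=\Sigma_yH'^T\Sigma_y$ is self-dual, with $\Sigma_y$ the second Pauli matrix tensored with the identity. The matrices $U$ and $U'$ are independent, from the COE and the circular symplectic ensemble (CSE), respectively.

\medskip
In the last case $\cL$ is an invariant block of the Lindblad operator with Hamiltonian $H\oplus H'$ and jump operator $\sqrt\gamma\,(U\oplus U')$. It acts on the coherences between two sectors in which time reversal squares to $+1$ and $-1$.

Put $\Sigma=1$ in class AI$^\dag$ and $\Sigma=\Sigma_y$ in class AII$^\dag$. The bilinear form $\Tr(\Sigma u^Tv)$ is symmetric in the first case and antisymmetric in the second. Writing $X^\sharp$ for the adjoint with respect to it, we have $\cL^\sharp=\cL$. If $\mathsf C$ is the unitary matrix of the form, $X^\sharp=X$ says that $\mathsf CX$ is symmetric or antisymmetric. In class A we set $\mathsf C=1$.

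The Gaussian ensembles of~\cite{AAKP} are, up to scale, $J=J_1$ in class A and $J=(J_1+J_1^\sharp)/\sqrt2$ otherwise. Here $J_1$ has independent centred complex Gaussian entries of equal variance, and $\sharp$ refers to a form of the same type. We write $J_d$ when the dimension is $d$ and this variance is $1/d$. The following notation covers all three classes:
\[
(\beta,q,\mathsf p)=(2,1,\det),\quad(1,1,\det),\quad(4,2,\Pf)\qquad\text{for }{\rm R}={\rm A},\ {\rm AI}^\dag,\ {\rm AII}^\dag.
\]
Eigenvalues and singular values are $q$-fold degenerate. When we list them, each Kramers pair is counted once.

\subsection{Statement of the results}

We first describe the limit. Let $x_1<x_2<\dots$ be the limit in law of $d$ times the smallest singular values of $J_d$. This is the hard edge process of a Laguerre ensemble, see (T5) below. Independently, let $\Gamma_1$ be an infinite matrix of standard complex Gaussians. Put $\Gamma=\Gamma_1$, $(\Gamma_1+\Gamma_1^T)/\sqrt2$ or $(\Gamma_1-\Gamma_1^T)/\sqrt2$ in the three classes. For a finite set $I\subset\mathbb N$, let $\Gamma_I$ be the principal submatrix formed by the $q\times q$ blocks labelled by $I$. We define
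\begin{equation}\label{Xi}
\Xi^{\rm R}(\zeta)=\sum_{I}(-\zeta)^{|I|}\,\frac{\mathsf p(\Gamma_I)}{\prod_{i\in I}x_i}.
\end{equation}

\begin{proposition}[Bulk limit of the Gaussian ensembles]\label{gauss}
The partial sums of~\eqref{Xi} over $I\subset\{1,\dots,k\}$ converge in probability, locally uniformly in $\zeta$. For $|z_0|<1$, the points $\sqrt d\,(\lambda-z_0)$, with $\lambda$ running over the eigenvalues of $J_d$, converge in law to the zeros of $\Xi^{\rm R}$.
\end{proposition}

Convergence of point processes refers to the vague topology. In class A the limit is the Ginibre process of density $1/\pi$, by~\cite{Ginibre}.

Let $E_j$ and $E_k'$ be the eigenvalues of $H$ and $H'$, with multiplicity. We fix a frequency $\varpi\ne0$ and assume:
\begin{itemize}
\item[(H1)] $\|H\|,\|H'\|\le C$, and each interval of length $\gamma^2$ contains at most $CN\gamma^2$ of the $E_j$ and of the $E_k'$.
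\item[(H2)] There is $\nu>0$ such that $(N\gamma)^{-2}\sum_{j,k}\delta_{(E_j-E_k'-\varpi)/\gamma^2}$ converges vaguely to $\nu$ times Lebesgue measure.
\end{itemize}
Thus $\nu$ is the density of Bohr frequencies at $\varpi$. For $\gamma\ge N^{-1/2+\kappa}$ these conditions hold, wherever this density is positive, for equally spaced levels. They also hold with high probability for independent levels with a continuous, compactly supported density, and for the levels of a Wigner matrix.

\begin{theorem}[Threefold way for Lindblad operators]\label{main}
Let $\kappa>0$ and $N^{-1/2}\le\gamma\le N^{-\kappa}$. Let $\cL$ be of class ${\rm R}\in\{{\rm A},{\rm AI}^\dag,{\rm AII}^\dag\}$ and assume {\rm(H1)} and {\rm(H2)}. Fix a real $\theta$ with $|\theta|<\pi\nu$ and put $\lambda_0=-\gamma+\theta\gamma^2-i\varpi$. As $N\to\infty$, the points
\[
\frac{N}{\sqrt2\,\gamma}\,(\lambda-\lambda_0),\qquad\lambda\text{ an eigenvalue of }\cL,
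\]
converge in law to the zeros of $\Xi^{\rm R}$, that is, to the bulk process of the Gaussian ensemble of class ${\rm R}$.
\end{theorem}

The scale corresponds to a constant density $N^2/(2\pi\gamma^2)$, with multiplicity, in a band of width $2\pi\nu\gamma^2$. The product of the two is $N^2\nu$, the number of Bohr frequencies per unit interval. In this sense the theorem covers the full width of the band.

\subsection{Notation and standard tools}

We write $\|\cdot\|_p$ for Schatten norms, $\|\cdot\|$ for the operator norm and $p'$ for the dual exponent. The relation $a\lesssim b$ means $|a|\le Cb$. The relation $a\prec b$ means that, for every $c>0$, the bound $|a|\le N^cb$ fails with probability smaller than any power of $1/N$. All quantities estimated in this way are H\"older continuous in time and in the spectral parameters, with polynomial constants. The estimates therefore extend from a fine grid to all parameters simultaneously. When estimating a martingale, we stop it as soon as a previously established bound fails.

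We use the following known results.
\begin{itemize}
\item[(T1)] A function $F$ of one or two independent Haar unitaries of size $N$, with Lipschitz constant $L$ for $\|\cdot\|_2$, satisfies $\mathbb P(|F-\E F|>y)\le Ce^{-cNy^2/L^2}$ \cite{MM}. This covers the COE and the CSE, which are $WW^T$ and $W\Sigma_yW^T\Sigma_y$ with $W$ Haar distributed.
\item[(T2)] The mean of $\Tr(PUQU^\dag)$ is $\Tr P\Tr Q/N$ for the CUE, and $(\Tr P\Tr Q\pm\Tr P\Sigma Q^T\Sigma)/(N\pm1)$ for the COE and the CSE. In the CUE and the COE, a moment of two entries of $U$ and two of $\bar U$ is a sum over pairings of their indices, with coefficients $O(N^{-2})$ \cite{BB}.
\item[(T3)] Consider matrices of size polynomial in $N$. If $\|\sum a_ja_j^\dag\|,\|\sum a_j^\dag a_j\|\le v$ and the $w_j$ are independent standard Gaussians, then $(\E\|\sum w_ja_j\|^4)^{1/4}\lesssim\sqrt{v\log N}$ \cite{Tropp}. A continuous martingale starting at zero whose two matrix brackets have norm at most $v$ satisfies $\sup\|M\|\prec\sqrt v$ \cite{BGM}.
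\item[(T4)] If $F(y,y')\ge0$ is log-supermodular in all coordinates, then the law with density proportional to $F(\cdot,y')$ is stochastically increasing in $y'$ \cite{KR}.
\item[(T5)] For the density proportional to $\prod_{i<j}(y_j-y_i)^\beta e^{-\beta\sum y_j/2}$ on $0<y_1<\dots<y_d$, each vector $(dy_1,\dots,dy_k)$ converges in law to a vector with positive entries \cite{RR}.
\end{itemize}

\section{Brownian motion of the jump operator}\label{sec:noise}

\subsection{The Lindblad operator as the endpoint of a flow}

By the invariance of the circular ensembles we may take $H$ and $H'$ diagonal. Set
\[
n=N^2\gamma^2\ge N,\qquad \delta=\kappa/1000,\qquad \eps=n^{-\delta}\ge\gamma^{1/16},\qquad\eta_*=n^{-1+\delta},\qquad t=n^{-1+12\delta}.
\]
Let $\cU(\rho)=U\rho U'^\dag$. Let $\Pi$ be the orthogonal projection onto the identity matrix if $U'=U$, and $\Pi=0$ in class AII$^\dag$. We define
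\[
D(\rho)=-i\gamma^{-2}(H\rho-\rho H'),\qquad Z=\gamma^{-1}(\cU-\Pi),\qquad z_0=\theta-i\varpi\gamma^{-2}.
\]
The operators $\gamma^{-2}(\cL+\gamma)$ and $D+Z$ have the same eigenvalues, except for at most one real one. We must therefore study $D+Z$ near $z_0$, in the variable $\zeta=\sqrt{n/2}\,(z-z_0)$. From now on $J$ is the Gaussian ensemble of class R on $\cM$, with variance $1/n$ in $J_1$.

Let $B_r$ and $B_r'$ be Hermitian Brownian motions with $\E\Tr(P\,dB)\Tr(Q\,dB)=\alpha N^{-1}\Tr(PQ)\,dr$. They are equal if $U'=U$ and independent otherwise. In class A we take $\alpha=1/2$ and the Stratonovich equation $dU=i\,dB\,U$. In the other classes we take $\alpha=1/4$ and
\[
dU=i(dB\,U+U\,dB^T),\qquad dU'=i(dB'\,U'+U'\,\Sigma\,dB'^T\Sigma).
\]
These flows preserve the circular ensembles, and we run them in stationarity. The It\^o drift of $U$ is a negative constant times $U$, and likewise for $U'$. From $\E\,dB\,P\,dB=\alpha N^{-1}\Tr P\,dr$ and $\E\,dB\,P\,dB^T=\alpha N^{-1}P^Tdr$ we obtain
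\begin{equation}\label{OU}
dZ=\big(-\tfrac12Z+O(n^{-1/2})\big)\,dr+\text{martingale},
\end{equation}
with the error measured in operator norm. Given $U$ and $U'$, the covariance of the martingale per unit time is that of the Gaussian operator
\[
\dot Z=\gamma^{-1}Z_1\ \ \text{(class A)},\qquad\dot Z=\gamma^{-1}(Z_1+Z_1^\sharp)\ \ \text{(otherwise)},\qquad Z_1(v)=i\big(B\,\cU(v)-\cU(v)B'\big).
\]
Here $B,B'$ are independent copies of the increments over unit time.

Fix $\tau_0=N^{-100}$ and $\tau_1\in[1-t,1]$. For $\tau_0\le\tau\le\tau_1$ put $X_\tau=D+\sqrt\tau\,Z_{\log\tau}$. This is a martingale with the covariance of $\dot Z$, up to a drift of norm $O((n\tau)^{-1/2})$. After time $\tau_1$ we freeze $U,U'$ and continue $X_\tau$ by an independent Brownian motion with the covariance of $J$. The endpoint $X_1$ is distributed as
\begin{equation}\label{Xtau}
X(\tau_1)=D+\sqrt{\tau_1}\,Z+\sqrt{1-\tau_1}\,J .
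\end{equation}
Throughout, $\|X_\tau-D\|\lesssim1/\gamma$, up to an event of negligible probability.

\subsection{The covariance on the resonant shell}

Let $\cC(u,v,u',v')$ denote either of the second moments
\[
\E_B\,(u,\dot Zv)\overline{(u',\dot Zv')},\qquad \E_B\,(u,\dot Zv)(u',\dot Zv'),
\]
and let $\cC_J$ be the same moment for $J$. With $\tilde b=\cU(b)$ and $\xi(a,b)=i\Tr(B\tilde ba)-i\Tr(B'a\tilde b)$, we have
\[
(u,Z_1v)=\xi(u^\dag,v),\qquad(u,Z_1^\sharp v)=\xi(\Sigma v^T,\bar u\Sigma).
\]
Hence $\cC$ is $N/n$ times a fixed linear combination of \emph{words}
\begin{equation}\label{word}
\Tr(w_1W_1w_2W_2w_3W_3w_4W_4),\qquad W_i\in\{1,U,U^\dag,U',U'^\dag\}.
\end{equation}
The $w_i$ are the four arguments in some order, possibly transposed, conjugated or multiplied by $\Sigma$. If $\sum_j1/p_j=1$, H\"older's inequality gives
\begin{equation}\label{holder}
|\cC|+|\cC_J|\lesssim (N/n)\,\mathsf H,\qquad\mathsf H=\|u\|_{p_1}\|v\|_{p_2}\|u'\|_{p_3}\|v'\|_{p_4}.
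\end{equation}

Divide the energy axis into consecutive windows of length $\sqrt\gamma$. Let $P_k$ and $P_k'$ be the corresponding spectral projections of $H$ and $H'$. By (H1) their ranks are $O(N\sqrt\gamma)$. Let $\cM_l$ be the range of $u\mapsto\sum_kP_kuP'_{k-l}$. This projection is an average of multiplications by unitaries, so it contracts all Schatten norms. The \emph{resonant shell} is the sum of the at most seven spaces $\cM_l$ with $|l\sqrt\gamma-\varpi|\le3\sqrt\gamma$. We write $\cP$ for the projection onto it, and $\cQ=1-\cP$. For $z=z_0+O(1)$,
\begin{equation}\label{off}
\|\cQ(D-z)^{-1}\|\lesssim\gamma^{3/2}.
\end{equation}

We next average $\cC$ over $U,U'$. In some words two unitaries cancel, as in $\Tr(\tilde baa'^\dag\tilde b'^\dag)=\Tr(b'^\dag b\,U'^\dag aa'^\dag U')$. Their mean is given by (T2). The others are crossed, such as $\Tr(\tilde ba\tilde b'a')$. In class AII$^\dag$ their mean vanishes by phase invariance.

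If $U'=U$, then $\xi(a,b)=i\Tr(B[\tilde b,a])$, so we may take all arguments traceless. By (T2), the mean of a crossed word is then a sum of products of at most two traces, with coefficients $O(N^{-2})$. It is therefore $O(\mathsf H/N)$. Up to $O(\mathsf H/N^2)$ we obtain
\begin{equation}\label{mean}
\E\,\xi(a,b)\overline{\xi(a',b')}=\frac{2\alpha}{N^2}\Tr(aa'^\dag)\Tr(bb'^\dag),\qquad
\E\,\xi(a,b)\xi(a',b')=\mathbf 1_{U'=U}\frac{2\alpha}{N^2}\Tr(aa')\Tr(bb').
\end{equation}
The first expression is the covariance of a Ginibre matrix and produces $\cC_J$. The second vanishes if both factors in one of its traces come from the shell, because $\varpi\ne0$. For the same reason the shell is traceless when $U'=U$.

\begin{lemma}[Uniform isotropy on the shell]\label{iso}
{\rm(i)} Fix $p_j\in[2,P]$ with $\sum_j1/p_j=1$ and $P<\infty$. Simultaneously for all $u,v,u',v'$ in the shell,
$|\cC-\cC_J|\prec\gamma^{1/(2P)}(N/n)\,\mathsf H$.

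{\rm(ii)} Let two of the arguments be arbitrary deterministic matrices of operator norm at most one. Simultaneously for all choices of the other two in the shell with $\|\cdot\|_2\le1$, we have $|\cC-\E\,\cC|\prec\gamma^{1/4}N/n$.
\end{lemma}

\begin{proof}
Let $F$ be one of the words. By~\eqref{mean} it suffices to bound $F-\E F$, and we may assume that each variable argument lies in one $\cM_l$.

Suppose first that these arguments are partial isometries, with ranks between $k_-$ and $k_+$, both values being attained. Each is a sum of at most $k_+$ rank-one matrices whose vectors lie in single windows. An $N^{-10}$-net of such tuples has cardinality $\exp(Ck_+N\sqrt\gamma\log N)$. The Lipschitz constant of $F$ in $(U,U')$ is $O(\sqrt{k_-})$, and $|F|\le k_-$. By (T1) and a union bound, simultaneously for all tuples,
\[
|F-\E F|\prec k_-\min\big\{1,(\sqrt\gamma\,k_+/k_-)^{1/2}\big\}\le\gamma^{1/(2P)}k_-^{1-1/P}k_+^{1/P}.
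\]
The last two factors together are at most the product of the Schatten norms of the variable arguments. This proves (i) for partial isometries, and (ii) with $P=2$.

A general $u\in\cM_l$ has a blockwise singular value decomposition. Thus $u=\sum_k(s_k-s_{k+1})u_k$, where $s_1\ge s_2\ge\dots$ are its singular values and $u_k\in\cM_l$ is a partial isometry of rank $k$. Since $s_k\le k^{-1/p}\|u\|_p$, summation by parts gives $\sum_k(s_k-s_{k+1})k^{1/p}\lesssim\|u\|_p\log N$. Multilinearity finishes the proof.
\end{proof}

\section{Resolvents down to the local scale}\label{sec:ll}

\subsection{Hermitisation and statement of the estimates}

For $Y=X-z$ and $\eta>0$ put $K=(YY^\dag+\eta^2)^{-1}$, $\widetilde K=(Y^\dag Y+\eta^2)^{-1}$ and
\[
\bY=\begin{pmatrix}0&Y\\Y^\dag&0\end{pmatrix},\qquad
G(\eta)=(\bY-i\eta)^{-1}=\begin{pmatrix}i\eta K&Y\widetilde K\\Y^\dag K&i\eta\widetilde K\end{pmatrix},\qquad
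\widehat A=\begin{pmatrix}0&A\\0&0\end{pmatrix}.
\]
The operator $T=(\bY^2+\eta^2)^{-1/4}$ is block diagonal, and $G=TOT$ with $O$ unitary. The two block projections are $\mathsf E_1$ and $\mathsf E_2$. We write $\av R=\Tr R/n$ and $g(\eta)=\eta\av K$. Primes on $g$, and on $h$ and $m$ below, denote derivatives.

For an operator $R=\sum_j|a_j\rangle\langle b_j|$ on $\cM$, the two partial traces are $(N/n)\sum_ja_jb_j^\dag$ and $(N/n)\sum_jb_j^\dag a_j$. We let $\|\varrho(R)\|$ be the larger of their norms. For block operators we also maximise over the diagonal blocks.

The objects belonging to $X=D$ carry the label $0$, and $m(\omega)=\omega\av{K_0(\omega)}$. By (H1), $\|\varrho(\Im G_0(\omega))\|\lesssim1$ for $\omega\gtrsim1$. By (H2), $m(\omega)\to\pi\nu\omega/\sqrt{\omega^2+\theta^2}$ if $z-z_0\to0$. The equation $m(\omega_0)=\omega_0$ therefore has a solution with $\omega_0^2\to\pi^2\nu^2-\theta^2>0$. At $\omega_0$ we define
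\begin{equation}\label{sigma}
\sigma=\omega_0^2\av{K_0\widetilde K_0}+\frac{|\av{Y_0^\dag K_0^2}|^2}{\av{K_0^2}}.
\end{equation}
Here $K_0=\widetilde K_0$, and (H2) gives $\av{K_0^2}\to1/(2\pi^2\nu^2)$ and $\av{Y_0^\dag K_0^2}=-\theta\av{K_0^2}+o(1)$. Hence $\sigma\to1/2$.

In parallel we treat the \emph{Gaussian case}, in which the dimension is $n$, $D=0$, $|z_0|<1$, and $X_\tau$ is a Brownian motion throughout. Then $\omega_0^2=1-|z|^2$ and $\sigma=1$. In this case one reads $N=n$, takes $\delta$ small, and replaces $\|\varrho(R)\|$ by the moduli of the normalised traces of the diagonal blocks.

\begin{proposition}[Local estimates]\label{ll}
Let $X=X(\tau_1)$, $z=z_0+O(n^{-1/2})$ and $\eta,\eta'\ge\eta_*$. Outside an event whose probability is smaller than any power of $1/N$, the following hold uniformly.
\begin{itemize}
\item[\rm(a)] $g\lesssim1$ and $\|\varrho(T^2)\|\prec1$. If $\eta\le n^{-1/2}$, then $g=\omega_0+o(1)$.
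\item[\rm(b)] $\eta\eta'\av{K(\eta)\widetilde K(\eta')}=\sigma+o(1)$ if $\eta,\eta'\le n^{-1/2}$.
\item[\rm(c)] $\|T\widehat1T\|_2\prec\sqrt n$ and $\|T\widehat1T\|\prec\eps^{1/8}\sqrt n$.
\item[\rm(d)] $\|T\widehat AT\|_2\prec\sqrt n$ for $A=X-D$, and for $A=J$ if $\tau_1=1-t$.
\end{itemize}
\end{proposition}

The rest of this section is the proof. For $\omega\in[\omega_0/2,n^2]$ we follow the characteristic $\eta_\tau=\omega-\tau m(\omega)$, and call it \emph{admissible} as long as $\eta_\tau\ge\eta_*$. We have
\[
\partial_\omega\eta_\tau=1-\tau m'=\eta_\tau/\omega+2\tau\omega^2\av{K_0^2}\gtrsim1 .
\]
At each time the admissible values of $\eta_\tau$ form an interval reaching up to $n^2/2$, and at $\tau=1$ this interval starts at $\eta_*$. Put $\be=\min(\eta,\gamma^{-5/4})$, or $\be=\eta$ in the Gaussian case. Along an admissible characteristic, $\int d\tau/\be\lesssim\log n$. Over a time interval of length $l$ we have $\int\be^{-1/2}d\tau\lesssim\sqrt l$. Finally, the spectral theorem gives
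\begin{equation}\label{dyadic}
T(\eta)^2\lesssim\sum_{k\ge0}\Im G(2^k\eta),
\end{equation}
where it suffices to sum over the $O(\log n)$ admissible values.

\subsection{Contractions of the noise}

Let $\bZ$ be the Hermitisation of $\dot Z$, and let $\cS[R]=\E_B\,\bZ R\bZ$ be the self-energy. Define $\cS_J$ in the same way from $J$. Up to a term of Schatten norm $O(\|R\|_p/n)$, the latter equals
\[
\cS_0[R]=\av{R\mathsf E_2}\mathsf E_1+\av{R\mathsf E_1}\mathsf E_2,\qquad\text{and}\qquad\cS_0[G]=ig .
\]

We call $T$ \emph{regular} if $\eta\ge\eta_*$, $\|X-D\|\lesssim1/\gamma$ and $\|\varrho(T^2)\|\prec1$. With the normalised norms $\|A\|_{(p)}=(n\be)^{-1/p}\|A\|_p$ we then have $\|T^2\|_{(p)}\prec1/\be$ for all $p\ge1$. If several values of $\eta$ occur next to an operator, we use the smallest. The identity $\cQ=\cQ(D-z)^{-1}(Y-(X-D))$, its analogue for $Y^\dag$, and~\eqref{off} give
\begin{equation}\label{QT}
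\|\cQ T\|^2\le\|\cQ T^2\|\lesssim\gamma^{3/2}+\gamma^{1/2}/\eta\lesssim\gamma^{1/4}/\be .
\end{equation}

Let $Q(R_1,R_2)$ be either $\E_B\Tr(R_1\bZ R_2\bZ)$ or $\E_B\Tr(R_1\bZ)\Tr(R_2\bZ)$. Let $Q_J$ be its analogue for $J$. Let $Q_0$ be $\Tr(R_1\cS_0[R_2])$ in the first case and $0$ in the second.

\begin{lemma}\label{contr}
Fix $p\in[2,\infty)$. Let $R_i=T_iA_iT_i'$, with regular $T_i,T_i'$ and arbitrary $A_i$. All of these may depend on $U,U'$. Then
\begin{equation}\label{Q}
|Q-Q_J|\prec\gamma^{1/(8p)}\,n\|A_1\|_{(p')}\|A_2\|_{(p)},\qquad|Q_J-Q_0|\lesssim\eps\,n\|A_1\|_{(p')}\|A_2\|_{(p)}.
\end{equation}
\end{lemma}

\begin{proof}
The second bound follows from $|Q_J-Q_0|\lesssim\|R_1\|_{p'}\|R_2\|_p/n$ and $\|T\|^2\le1/\be$.

For the first, we treat the blocks separately. Let $w$ be a standard complex Gaussian element of $\cM$, so that $TAw$ is a random $N\times N$ matrix. We claim that, for $2\le l\le\infty$,
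\begin{equation}\label{khin}
\big(\E_w\|TAw\|_l^4\big)^{1/4}\prec(n/N)^{1/2}N^{1/l}\|A\|_{(l)},
\end{equation}
with an additional factor $\gamma^{1/(4l)}$ if $T$ is replaced by $\cQ T$. For $l=\infty$ this is (T3), with $v\le(n/N)\|\varrho(T^2)\|\|A\|^2$. For $l=2$ the left side is $O(\|T\|\|A\|_2)$, and~\eqref{QT} gives the additional factor. Complex interpolation in $A$ yields the other values of $l$.

Factorise $A_i=A_i'A_i''^\dag$, using the square root of $|A_i|$ in both factors. Then $R_i=\E_w|T_iA_i'w\rangle\langle T_i'A_i''w|$. So $Q-Q_J$ is a finite sum of averages of $\cC-\cC_J$ over such random arguments. Split each argument with $\cP+\cQ$, and use the exponent $2p'$ for those from $R_1$ and $2p$ for those from $R_2$. If all four lie in the shell, apply Lemma~\ref{iso}(i). Otherwise apply~\eqref{holder} and use the factor gained from $\cQ$. In both cases~\eqref{khin} gives the claim.
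\end{proof}

Taking $p=2$ we find in particular
\begin{equation}\label{var}
\E_B|\Tr(TAT\,\bZ)|^2\prec\eps\|A\|_2^2/\be .
\end{equation}

Lemma~\ref{contr} gains nothing at $p=\infty$. To bound the self-energy in operator norm we need one more quantity. For a block $\sum_j|a_j\rangle\langle b_j|$ of $R$ consider the maps
\[
\cT_R(x)=\frac Nn\sum_ja_j\,x\,b_j^\dag,\qquad x\in\cM,
\]
together with their variants in which the two factors are interchanged, transposed or multiplied by $\Sigma$. Let $[R]$ be the maximum, over all blocks and variants, of the norm of $\cT_R$ on $(\cM,\|\cdot\|_2)$ and of $\|\cT_R(x)\|$ for $x\in\{1,U,U^\dag,U',U'^\dag\}$. In a word~\eqref{word}, the two factors coming from $R$ are either adjacent or opposite. This and~\eqref{khin} with $l=\infty$ give
\begin{equation}\label{semi}
\|\cS[R]\|+\|\cS_0[R]\|+\|\varrho(R)\|\lesssim[R],\qquad[TAT]\prec\|A\|\quad\text{for regular }T.
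\end{equation}

For the deterministic resolvent $G_0=G_0(\omega)$, $\omega\gtrsim1$, we have
\begin{equation}\label{init}
\|(\cS-\cS_0)[G_0]\|\prec1,\qquad\|\cP\,(\cS-\cS_0)[G_0]\,\cP\|\prec\gamma^{1/4}.
\end{equation}
The first bound is~\eqref{semi}. For the second, write $G_0=\E_w|T_0Ow\rangle\langle T_0w|$. These arguments are independent of $U,U'$, and their operator norms are of order $(n/N)^{1/2}$, up to logarithms. Lemma~\ref{iso}(ii) and Minkowski's inequality in $w$ allow us to replace $\cC$ by its mean~\eqref{mean}. There, a trace containing both shell vectors is either zero or their scalar product. These terms give $\cS_0[G_0]+O(1/n)$. The terms with the shell vectors in different traces are $O(\|G_0\|/n)$.

\subsection{The self-energy along characteristics}

Let $G_\tau$ be the resolvent of $X_\tau$ at $\eta_\tau$, and let $\cS$ refer to the noise at time $\tau$. By It\^o's formula,
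\begin{equation}\label{flow}
dG=-G\,d\bY\,G+G\,\cE\,G\,d\tau,\qquad\cE=\cS[G]-im=\cE'+i(g-m),\qquad\cE'=(\cS-\cS_0)[G].
\end{equation}

\begin{lemma}\label{self}
Along all admissible characteristics, $\|\varrho(G_\tau-G_0)\|\prec\eps^{1/2}$ and $\|T\cE T\|\prec\eps^{1/2}/\be$. Moreover $\int|g'|\,d\tau\lesssim1$. For bounded $\omega$,
\begin{equation}\label{gprime}
g'=\frac{m'}{1-\tau m'}+O_\prec(\eps^{1/4}/\eta).
\end{equation}
\end{lemma}

\begin{proof}
Stop the flow when $\|\varrho(G_\tau-G_0)\|$ reaches $(\log n)^{-4}$ on some admissible characteristic. Before that time all $T$ are regular by~\eqref{dyadic}, and $\|\cE\|\prec1$ by~\eqref{semi}.

Suppose that $|g-m|\le\vartheta$ on all admissible characteristics. We have $|g''|\lesssim\eta^{-2}$. A forward difference quotient with step $\sqrt\vartheta\,\eta$ then gives~\eqref{gprime} with error $O(\sqrt\vartheta/\eta)$. For $\eta\ge1$ we simply use $|g'|\le g/\eta$. With $\vartheta=(\log n)^{-4}$ we get $\int|g'|\,d\tau\lesssim1$ up to the stopping time.

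Integrating~\eqref{flow}, we write
\begin{equation}\label{duhamel}
G_\tau=G_0+M_\tau+R_\tau+\int_{\tau_0}^\tau G\,\cE\,G\,d\tau',
\end{equation}
where $M$ is the martingale part. The term $R$ collects the drift of $X$ and the negligible error at time $\tau_0$. By~\eqref{semi}, $[R]\prec n^{-1/2}$.

\smallskip\noindent\emph{The martingale.} We claim that $[M]\prec\eps^{1/2}$. By~\eqref{var}, the quadratic variation of $\Tr(y\,\cT_M(x))$ grows at the rate
\[
O_\prec(\eps/\be)\,(N/n)^2\,\E|\Tr(y\,a\,x\,b^\dag)|^2 .
\]
Here $a$ and $b$ are independent matrices of the form $Tw$, modified according to the variant of $\cT$. By~\eqref{khin}, $\E\|a\|^2\|b\|^2\prec(n/N)^2$.

If $\|x\|_2=1$, the sum of these rates over an orthonormal basis of matrices $y$ is $O_\prec(\eps/\be)$. The same holds with $x$ and $y$ exchanged. If $x$ is unitary and $y=ef^\dag$, the same bound holds when one of the unit vectors $e,f$ runs through an orthonormal basis. By (T3), the norm of the map $\cT_M$ is $O_\prec(\eps^{1/2})$. So is $\|\int\cT_{dM}(x_\tau)\|$ for each adapted unitary process $x_\tau$. This settles $x=1$.

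For $x=U$, It\^o's product rule gives three further terms in $d\cT_M(U)$, over a range of $r=\log\tau$ of length $O(\log N)$.
\begin{itemize}
\item The drift of $U$ gives $-c\,\cT_M(U)\,dr$ with $c>0$. This damping at most doubles the supremum of the other contributions.
\item The noise of $U$ gives a martingale. Summing over an orthonormal basis of $\cM$ shows that its brackets grow at a rate $O(n^{-1})\max(\|\varrho(MM^\dag)\|,\|\varrho(M^\dag M)\|)$, blockwise. The square root of this maximum is a norm of $M$. For $TAT$ it is $O_\prec(\|A\|\be^{-1/2})$. By~\eqref{duhamel} the rate is therefore $O_\prec(1/(n\be))=O_\prec(\eps)$.
\item The covariation of $(u,dX\,v)$ with $dU$ has norm $O(\|u\|\|v\|/(N\gamma))\,dr$. Represent both resolvents in $dM$ by Gaussian arguments. By~\eqref{khin}, the covariation $\cT_{dM}(dU)$ has rate $O_\prec\big((N/n)(n/N)^2/(N\gamma)\big)=O_\prec(\gamma)$.
\end{itemize}
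The other unitaries are treated identically, and the claim follows.

\smallskip\noindent\emph{The contraction.} Fix $p\ge2$ and a characteristic. Let $e$ and $e'$ be the suprema, up to the stopping time, of $\be\|T\cE T\|_{(p)}$ and $\be\|T\cE'T\|_{(p)}$. For $\tau\le\tau_1$ we apply $\cS-\cS_0$ to each term of~\eqref{duhamel}.

The term $G_0$ contributes $O_\prec(\gamma^{1/8})$ to $e'$, by~\eqref{init}, \eqref{QT} and $\|T\|_{(p)}\prec\be^{-1/2}$. The terms $M$ and $R$ contribute $O_\prec(\eps^{1/2})$, by~\eqref{semi}. For the integral we use Lemma~\ref{contr} and duality, with $R_1$ built from $T_\tau$ and $R_2=G_{\tau'}\cE_{\tau'}G_{\tau'}$. Since $\int d\tau'/\be\prec1$, this gives
\[
e'\prec\eps^{1/2}+(\gamma^{1/(8p)}+\eps)\,e .
\]
For $\tau>\tau_1$, and in the Gaussian case, $\|\cE'\|\lesssim1/(n\eta)\le\eps$, so the same bound holds.

Now take the trace of the first block in~\eqref{flow}, and use $\av{G^2\mathsf E_1}=g'$. The contribution of $\cE'$ is at most $n^{-1}\|T\cE'T\|_p\|T^2\|_{p'}\prec e'/\be$. Therefore
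\[
g-m=\int g'\,(g-m)\,d\tau+O_\prec(\eps^{1/2}+e').
\]
Gronwall's inequality gives $g-m\prec\eps^{1/2}+e'$, and hence $e\prec\eps^{1/2}+e'$. The two inequalities imply $e\prec\eps^{1/2}$.

Since $p$ is arbitrary and $n\be$ is polynomially bounded, we get $\|T\cE T\|\prec\eps^{1/2}/\be$. Then~\eqref{duhamel} and~\eqref{semi} give $\|\varrho(G_\tau-G_0)\|\prec\eps^{1/2}$. So the flow is not stopped, and~\eqref{gprime} follows with $\vartheta\prec\eps^{1/2}$.
\end{proof}

At $\tau=1$ a small $\eta$ corresponds to $\omega=\omega_0+O(\eta)$. This proves Proposition~\ref{ll}(a).

\subsection{Products of resolvents}

Let $G_1,\dots,G_l$, $l\ge2$, follow admissible characteristics, and let $A_1,\dots,A_l$ be constant. It\^o's formula gives
\begin{equation}\label{chain}
d\av{G_1A_1\cdots G_lA_l}=\sum_{i<j}\sum_{a=1,2}\av{G_iA_i\cdots G_j\mathsf E_a}\av{G_jA_j\cdots G_i\mathsf E_{3-a}}\,d\tau+d(\text{error}),
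\end{equation}
with cyclic indices. If $n^{-1}\prod_j\|T_jA_jT_{j+1}\|_2\le\mathsf P$ up to time $\tau$, with $\mathsf P$ deterministic, then the error is $O_\prec(\eps^{1/2}\mathsf P)$. Indeed, the martingale is bounded by~\eqref{var}, and the covariation of two different resolvents by~\eqref{Q} with $p=2$. The terms with $\cE$ or with the drift of $X$ are bounded by Lemma~\ref{self} and the fact that a product of at least two Hilbert--Schmidt operators has trace norm at most the product of their $\|\cdot\|_2$ norms.

\smallskip\noindent{\bf Two resolvents.} We consider two choices of an observable $A$. The first is $A=1$, with $t_A=1$. The second is $A=X_\tau-X_{\tau'}$ for $\tau\ge\tau'$, with a fixed $\tau'\le1-t$ and $t_A=1-\tau'$. Define
\[
h(\eta)=\av{AY^\dag K},\qquad S(\eta,\eta')=\eta\eta'\av{K(\eta)A\widetilde K(\eta')A^\dag}=-\av{G(\eta)\widehat AG(\eta')\widehat A^\dag},
\]
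so that $h'=i\av{G^2\widehat A}$. Let $\Lambda$ be the maximum of $n^{-1/2}\|T(\eta)\widehat AT(\eta')\|_2$ over admissible pairs. By~\eqref{dyadic}, $\Lambda^2\prec\max S$. We stop when $\Lambda$ reaches $\Lambda_*=N^c\sqrt{t_A}$, for a small $c>0$.

The block form of $G$ shows that $\av{G(\eta)\widehat AG(\eta')\mathsf E_a}$ is $i\eta$ or $i\eta'$ times
\[
\av{AY^\dag K(\eta)K(\eta')}=-\frac{h'_{\rm av}}{\eta+\eta'},
\]
where $h'_{\rm av}$ is the mean of $h'$ between $\eta$ and $\eta'$. For constant $A$, formula~\eqref{chain} becomes
\begin{equation}\label{hS}
dh'=g'h'\,d\tau+d(\text{error}),\qquad dS=\frac{2\eta\eta'}{(\eta+\eta')^2}\,|h'_{\rm av}|^2\,d\tau+d(\text{error}).
\end{equation}
The errors are $O_\prec(\eps^{1/2}\Lambda_*\be^{-1/2})$ and $O_\prec(\eps^{1/2}\Lambda_*^2)$, respectively.

If $A$ evolves, there are additional terms containing $dA=dX$. In each new covariation, a single resolvent stands between the two differentials on one side, and $\|\cS[G]\|\prec1$ holds blockwise. The new rate in $dh'$ is thus $O_\prec(\|G^2\|_1/n)=O_\prec(1/\be)$. The new rates in $dS$ are $O_\prec(1)$ and $O_\prec(\|G\widehat AG\|_1/n)=O_\prec(\Lambda_*\be^{-1/2})$. By~\eqref{var}, the new martingale and drift terms contribute $O_\prec(1)$ to $h'$ and $O_\prec(\Lambda_*n^{-1/2})$ to $S$.

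The initial values are $O(1)$ for $A=1$ and zero otherwise. In both cases we conclude that
\[
h'\prec1+\eps^{1/2}\Lambda_*\be^{-1/2},\qquad S\prec t_A+\Lambda_*\sqrt{t_A}+\eps^{1/2}\Lambda_*^2 .
\]
The last bound is smaller than $\Lambda_*^2$ by a power of $N$. So the flow is not stopped, and $\Lambda\prec\sqrt{t_A}$. This gives the first bound in (c). With $\tau'=\tau_0$ and $\tau'=1-t$ it gives (d).

For $A=1$ and bounded $\omega$, equations~\eqref{gprime} and~\eqref{hS} yield
\[
h'=\frac{h_0'}{1-\tau m'}+O_\prec(\eps^{1/4}+\eps^{1/2}\eta^{-1/2}).
\]
Two characteristics ending below $n^{-1/2}$ start at $\omega_0+O(n^{-1/2})$, and their ratio tends to one for each $\tau<1$. Integration of~\eqref{hS} gives
\[
S=\omega_0^2\av{K_0\widetilde K_0}+\frac{|h_0'|^2}{2(1-m')}+o(1).
\]
At $\omega_0$ we have $h_0'=-2\omega_0\av{Y_0^\dag K_0^2}$ and $1-m'=2\omega_0^2\av{K_0^2}$. This proves (b).

\smallskip\noindent{\bf Four resolvents.} Apply~\eqref{chain} to $\av{(G(\eta)\widehat1G(\eta')\widehat1^\dag)^2}$, for which $\mathsf P\prec n$. A trace on the right side with $j$ factors $\widehat1$ or $\widehat1^\dag$ is $O_\prec(\be^{-1/2})$ for $j=1$, and $O_\prec(n^{j/2-1}/\be)$ for $j=2,3$. The drift is therefore $O_\prec(\eps^{1/2}n/\be)$. It follows that
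\[
\big\|(\Im G(\eta))^{1/2}\,\widehat1\,(\Im G(\eta'))^{1/2}\big\|_4^4\prec\eps^{1/2}n^2 .
\]
Together with~\eqref{dyadic}, this gives the second bound in (c). Proposition~\ref{ll} is proved.\qed

\section{Bulk limit with a small Gaussian component}\label{sec:gibbs}

\begin{proposition}\label{div}
For $X=X(1-t)$, and also in the Gaussian case, the points $\zeta=\sqrt{n\sigma}\,(\lambda-z_0)$, with $\lambda$ running over the eigenvalues of $X$, converge in law to the zeros of $\Xi^{\rm R}$.
\end{proposition}

This contains Proposition~\ref{gauss}; the convergence of the series is shown in Subsection~\ref{sec:minor}. We use polar coordinates for general, symmetric and antisymmetric complex matrices~\cite{Hua}. Such a matrix is $W_1\mathsf SW_2$ with unitary $W_1,W_2$, where $W_2=W_1^T$ in the last two cases. The matrix $\mathsf S$ is diagonal with entries $s_j$, or block diagonal with blocks $s_j\bigl(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\bigr)$. Lebesgue measure is Haar measure times
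\begin{equation}\label{jac}
\prod_{i<j}|s_j^2-s_i^2|^\beta\prod_jd(s_j^2).
\end{equation}

Let $s_1<s_2<\dots$ be the singular values of $Y=X-z_0$, and put $x_j=n\omega_0s_j$ and $b=\lfloor n^{2\delta}\rfloor$. Split $Y=Y_{\rm lo}+Y_{\rm hi}$, where $Y_{\rm lo}$ carries $s_1,\dots,s_b$. Choose orthonormal frames of the left and right kernels of $\mathsf CY_{\rm hi}$, as measurable functions of $Y_{\rm hi}$. In the two symmetric classes take them related by transposition. In these frames $\mathsf CY_{\rm lo}$ is a matrix $L$ of size $d=qb$, of the same symmetry type.

\subsection{Reduction to the low block}

We work on the event of Proposition~\ref{ll}. The functions $y\mapsto a(1+y^2)/(y^2+a^2)$, $a>0$, span a dense subspace of $C([0,\infty])$, by uniqueness of the Stieltjes transform. Hence (a) implies that, on every scale $\eta$ between $b/n$ and $b^4/n$, the singular values have asymptotic density $2n\omega_0/\pi$, with multiplicity. Thus
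\begin{equation}\label{rigid}
x_j=(1+o(1))\,\frac{\pi qj}2\quad\text{uniformly for }b\le j\le b^4,\qquad\sum_{j>b^4}x_j^{-2}\lesssim b^{-4},
\end{equation}
where the second bound follows from $g(b^4/n)\lesssim1$.

Let $u_i$ and $v_j$ run through the left and right singular vectors, and take $\eta=b/n$. The same argument in two variables, based on (b), shows that the measure with masses $|(u_i,v_j)|^2/(n\eta^2)$ at the points $(s_i/\eta,s_j/\eta)$ tends vaguely to $4\sigma/\pi^2$ times Lebesgue measure. Let $C$ be $\omega_0\sqrt{n/\sigma}$ times the compression of $\mathsf C$ to the two frames. We obtain
\begin{equation}\label{C}
\|C\|_2^2=(1+o(1))\,\frac{n\omega_0^2}{\sigma}\cdot\frac{4\sigma ns_b^2}{\pi^2}=(1+o(1))\,d^2,\qquad\|C\|=o(d).
\end{equation}
The second statement follows from (c), since $T(b/n)^2$ is of order $n/b$ on the low block.

Now let $z=z_0+\zeta/\sqrt{n\sigma}$ with $\zeta$ bounded. Multiply $X-z$ on both sides by the blocks of $T(b/n)$. The high block of $Y$ then has a bounded inverse. By (c), the perturbation $z-z_0$ has operator norm $O_\prec(\eps^{1/8})$ and Hilbert--Schmidt norm $O_\prec(1)$. The high block of $X-z$ is therefore invertible, and the correction in its Schur complement has Hilbert--Schmidt norm $O_\prec(\eps^{1/8})$. Undoing the multiplication, we see that the rescaled eigenvalues in a bounded set are the zeros of
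\begin{equation}\label{pencil}
\mathsf p\big(n\omega_0L-V(\zeta)\big),\qquad V(0)=0,\qquad\|V(\zeta)-\zeta C\|_2=o(d).
\end{equation}
The matrix $V$ is holomorphic, has the symmetry type of $L$, and depends on $Y_{\rm hi}$ only. The estimate is locally uniform in $\zeta$.

\subsection{Resampling the low block}

Write $X=X_{1-t}+\sqrt t\,J$, and condition on $X_{1-t}$ and $Y_{\rm hi}$. The law of $L$ is obtained from~\eqref{jac}, restricted to $s_b<s_{b+1}$ and multiplied by $\exp(-c(n/t)\|L-L_0\|_2^2)$. Here $c\in\{1,1/2\}$, and $L_0$ is the compression of $\mathsf C(X_{1-t}-z_0)$.

Every allowed $L$ has $\|L\|_2\lesssim b^{3/2}/n$. For the actual value of $L$, part (d) gives $\|L-L_0\|_2\prec\sqrt t\,b/\sqrt n$. This bounds $L_0$, which is fixed by the conditioning. The oscillation of the exponent over all allowed $L$ is thus
\[
O_\prec\big(b^3/(nt)+b^{5/2}/\sqrt{nt}\big)=O_\prec(b^{-1/2}).
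\]
By~\eqref{rigid}, the product of $(1-s_i^2/s_j^2)^\beta$ over $i\le b$ and $j>b^4$ is $1+O(1/b)$.

So, with probability tending to one, the conditional law of $L$ is $o(1)$-close in total variation to the following law. The unitaries in $L=W_1\mathsf SW_2$ are Haar distributed and independent of $\mathsf S$. The variables $y_i=x_i^2$, $i\le b$, have density proportional to
\begin{equation}\label{local}
\prod_{i\le b,\ i<j\le b^4}(y_j-y_i)_+^\beta\,\prod_{i\le b}\mathbf 1_{y_i>0}.
\end{equation}

This function is log-supermodular in all variables, and it is homogeneous. Let $x^*$ have the law~\eqref{local} with the boundary values $x_j=\pi qj/2$, $b<j\le b^4$. By (T4) and~\eqref{rigid}, $(x_1,\dots,x_b)$ lies stochastically between $(1-o(1))x^*$ and $(1+o(1))x^*$. This also applies to the Gaussian case at $z_0=0$, in a dimension $n+O(1)$ and with the same $b$. There the squared singular values form a Laguerre ensemble by~\eqref{jac}. Hence (T5) shows that in all cases $(x_1,\dots,x_k)$ converges, for each $k$, to the hard edge process used in~\eqref{Xi}.

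We also need a lower bound:
\begin{equation}\label{lower}
\lim_{c\downarrow0}\ \liminf_{n\to\infty}\ \mathbb P\big(x_j\ge cj^{2/3}\text{ for all }j\le b\big)=1 .
\end{equation}
The event is increasing, so it suffices to consider the Gaussian case at $z_0=0$. Gaussian integration by parts in $\av{YY^\dag K}=1-\eta g$ gives $\E g^2\le1+O(\E g/(n\eta))$. Thus $\E g\lesssim1$ for $n\eta\ge1$, and $\E\#\{j:x_j\le y\}\lesssim y$ for $y\ge1$. Markov's inequality yields $\mathbb P(x_j\le2j^{2/3})\lesssim j^{-1/3}$, which is summable over dyadic $j$. The first few $x_j$ are controlled by (T5). This proves~\eqref{lower}, and the same bound for the limiting process.

\subsection{Expansion in principal minors}\label{sec:minor}

Put $\widetilde V=W_1^\dag VW_2^\dag$. Up to a non-zero constant, the function~\eqref{pencil} equals
\begin{equation}\label{exp}
\sum_{I\subset\{1,\dots,b\}}(-1)^{|I|}\,\frac{\mathsf p(\widetilde V(\zeta)_I)}{\prod_{i\in I}x_i}.
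\end{equation}
For fixed $x$ the terms are orthogonal in $L^2$, by the invariance of Haar measure under diagonal phases. We claim that, for $|I|=k$,
\begin{equation}\label{minor}
\E|\mathsf p(\widetilde V_I)|^2\le k!\,\big(2e\|V\|_2/d\big)^{2k}.
\end{equation}

To see this, replace the $qk$ relevant rows of $W_1^\dag$ by a standard Gaussian $qk\times d$ matrix $\mathsf G$, and do the same for $W_2$. The matrix $\mathsf G$ is the product of $(\mathsf G\mathsf G^\dag)^{1/2}$ and of independent Haar distributed rows. Moreover $\E\det\mathsf G\mathsf G^\dag=d!/(d-qk)!\ge(d/e)^{qk}$. The replacement therefore multiplies the second moment by at least $(d/e)^{2k}$.

Bring $V$ to its normal form and apply the Cauchy--Binet formula or its Pfaffian version. The terms are again orthogonal. Let $e_k\le\|V\|_2^{2k}/k!$ be the $k$-th elementary symmetric function of the squared singular values of $V$. The Gaussian second moment is as follows.

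\smallskip\noindent{\bf Class A:} each term contains two independent $k\times k$ Gaussian determinants, giving $(k!)^2e_k$.

\noindent{\bf Class AI$^\dag$:} each term contains the square of one such determinant, giving $k!(k+1)!\,e_k$.

\noindent{\bf Class AII$^\dag$:} each term contains one $2k\times2k$ Gaussian determinant, giving $(2k)!\,e_k$.

\smallskip\noindent All three are at most $4^k(k!)^2e_k$, and~\eqref{minor} follows.

For every constant $C_1$, the series $\sum_IC_1^{|I|}|I|!\prod_{i\in I}i^{-4/3}$ converges. Indeed, for $|I|=k$ we have $\prod_{i\in I}i^{-1/6}\le(k!)^{-1/6}$, and the sum of $\prod_{i\in I}i^{-7/6}$ over such $I$ is at most $(\sum_ii^{-7/6})^k/k!$. On the event in~\eqref{lower}, the terms of~\eqref{exp} with $I\not\subset\{1,\dots,l\}$ therefore have a sum that is small in $L^2$ for large $l$, uniformly in $n$ and in bounded $\zeta$. By the mean value property, the same holds for its supremum on compact sets.

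It remains to consider a corner of $\widetilde V$ of fixed size. By~\eqref{pencil} we may replace $V$ by $\zeta C$. As $\mathsf G\mathsf G^\dag/d\to1$, the corner of $W_1^\dag CW_2^\dag$ has the same limit as $\mathsf GC\mathsf G'/d$. Here $\mathsf G'=\mathsf G^T$ in the symmetric classes, and $\mathsf G'$ is independent in class A. With $C$ in normal form this is a sum of independent centred terms. By~\eqref{C} and Lyapunov's central limit theorem it converges to the corresponding corner of $\Gamma$.

By Fatou's lemma, $\E|\mathsf p(\Gamma_I)|^2\le k!(2e)^{2k}$. The same tail estimate thus shows that the series~\eqref{Xi} converges. Moreover,~\eqref{exp} converges in law to $\Xi^{\rm R}$, locally uniformly. Since $\Xi^{\rm R}(0)=1$, Hurwitz's theorem gives the convergence of the zeros. This proves Propositions~\ref{div} and~\ref{gauss}.\qed

\section{Removing the Gaussian component}\label{sec:comp}

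We compare $X(1-t)$ with $X(1)=D+Z$. For a smooth function $F$ of a matrix, let $\cC F$ and $\cC_JF$ be the averages of its second derivative in the directions $\dot Z$ and $J$. The stationarity of~\eqref{OU} and Gaussian integration by parts give, at $X=X(\tau)$ with $\tau\in[1-t,1]$,
\begin{align}
\partial_\tau\E F&=\tfrac12\E(\cC F-\cC_JF)+O(n^{-1/2})\,\E\|\nabla F\|_1,\label{interp}\\
\E\,\partial_{X-D}F&=\E\big(\tau\,\cC F+(1-\tau)\,\cC_JF\big)+O(n^{-1/2})\,\E\|\nabla F\|_1.\label{stein}
\end{align}
Let $\Omega$ be the event on which Proposition~\ref{ll} and the estimates leading to it hold for all $z$ under consideration. Its complement is negligible against all polynomial bounds.

Fix a real $f\in C_c^\infty(\mathbb C)$. Put $z=z_0+\zeta/\sqrt{n\sigma}$ and $\ell(\zeta,\eta)=\log\det(YY^\dag+\eta^2)$. Girko's formula reads
\[
q\sum_\lambda f\big(\sqrt{n\sigma}(\lambda-z_0)\big)=\frac1{4\pi}\int\Delta f(\zeta)\,\ell(\zeta,0)\,d^2\zeta .
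\]
With $\eta_-=n^{-1-3\delta}$, we split $\ell(0)$ into $\ell(\eta_*)$, $\ell(\eta_-)-\ell(\eta_*)$ and $\ell(0)-\ell(\eta_-)$.

\smallskip\noindent{\bf The regularised part.} We have $\Delta_\zeta\ell(\zeta,\eta_*)=4\sigma^{-1}\eta_*^2\av{K\widetilde K}$. By Proposition~\ref{ll}(b), this part tends in probability to $\pi^{-1}\int f$, at both endpoints.

\smallskip\noindent{\bf The smallest singular value.} We show that, uniformly for $0<a\le\eta_*$,
\begin{equation}\label{wegner}
\mathbb P(s_1\le a,\ \Omega)\le n^{1+\delta+o(1)}\,a .
\end{equation}
Write $\eta=\eta_*$ and apply~\eqref{stein} to $F=\Tr[(\bY^2+a^2)^{1/2}-(\bY^2+\eta^2)^{1/2}]$. Its gradient is $\psi(\bY)$, where
\[
\psi(x)=\frac x{\sqrt{x^2+a^2}}-\frac x{\sqrt{x^2+\eta^2}},\qquad|\psi(x)|\le\frac{\eta^2}{x^2+\eta^2}.
\]
Thus $\|\nabla F\|_1\lesssim n\eta$. By Proposition~\ref{ll}(d), the left side of~\eqref{stein} is at most of order $\eta^2\|T^2\|_2\sqrt n\prec n\eta^{3/2}$.

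The second derivative of $F$ in a Hermitian direction $W$ is $\sum_{i,j}\psi[\mu_i,\mu_j]\,|W_{ij}|^2$. Here the $\mu_i$ are the eigenvalues of $\bY$, the entries of $W$ refer to its eigenbasis, and $\psi[x,y]$ is the divided difference. We have
\[
\psi[x,y]\ge\frac ca\,\mathbf 1_{|x|,|y|\le a}-\frac{C\eta}{\sqrt{x^2+\eta^2}\sqrt{y^2+\eta^2}} .
\]
For $|x|,|y|\le2\eta$ this is clear from the derivatives of the two terms of $\psi$. Otherwise let $|y|\ge|x|$. If $|x-y|\ge|y|/2$, use the bound on $|\psi|$. If not, use $|\psi'|\lesssim\eta^2/|y|^3$ between $x$ and $y$.

By~\eqref{semi}, the negative term contributes $O_\prec(\eta\|\cS[T^2]\|\Tr T^2)=O_\prec(n\eta)$, and similarly for $J$. Outside $\Omega$ it has a polynomial bound independent of $a$.

For the positive term, let $P_1$ and $P_2$ project onto the left and right singular spaces of $s_1$, of dimension $k\ge q$. Then $\E\|P_1JP_2\|_2^2\ge k^2/(2n)$. By the first bound in~\eqref{Q}, replacing $J$ by $\dot Z$ changes this quantity by $O_\prec(\gamma^{1/16}\eta k)$, which is much smaller. The positive term is therefore at least $c/(an)$ on $\{s_1\le a\}\cap\Omega$. This proves~\eqref{wegner}.

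On $\Omega$ there are $O(n^\delta)$ singular values below $\eta_*$. Hence
\[
0\le\ell(\eta_-)-\ell(0)\le Cn^\delta\log(1+\eta_-^2/s_1^2)+2\eta_-^2\Tr K(\eta_*).
\]
By~\eqref{wegner}, the expectation of this over $\Omega$ is at most $n^{-\delta+o(1)}$. So the third part tends to zero in probability, at both endpoints.

\smallskip\noindent{\bf The intermediate part.} Let $F$ be the exponential of $\frac i{4\pi}\int\Delta f\,[\ell(\eta_-)-\ell(\eta_*)]\,d^2\zeta$. We have
\[
\ell(\eta_-)-\ell(\eta_*)=i\int_{\eta_-}^{\eta_*}\Tr G(\eta)\,d\eta .
\]
In a direction $W$, the first two derivatives of $\Tr G$ are $-\Tr(G^2W)$ and $2\Tr(G^2WGW)$. For $\eta\in[\eta_-,\eta_*]$ we can write $G(\eta)^2=T_*AT_*$ with $T_*=T(\eta_*)$, where
\[
\|A\|_{(1)}+\|A\|_{(2)}\prec n^{8\delta}/\eta_* .
\]
By the first bound in~\eqref{Q} with $p=2$, the products of two first derivatives contribute $O_\prec(\gamma^{1/16}n^{1+16\delta})$ to $\cC F-\cC_JF$.

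In the second derivative we put $\eta^*=\gamma^{-5/4}$ and decompose the remaining resolvent as
\[
G(\eta)=G_0(\eta^*)+\big(G(\eta^*)-G_0(\eta^*)\big)-i\int_\eta^{\eta^*}G(\eta')^2\,d\eta' .
\]
For $\eta'\ge\eta_*$ we have $G(\eta')^2=TAT$ with $T=T(\eta')$ and $\|A\|_{(2)}\prec1/\eta'$. By~\eqref{Q}, the integral again contributes $O_\prec(\gamma^{1/16}n^{1+16\delta})$.

Since $\|X-D\|/\eta^*\lesssim\gamma^{1/4}$, the middle term is $T_0AT_0$ with $\|A\|\lesssim\gamma^{1/4}$. Then~\eqref{semi}, \eqref{init} and~\eqref{QT} give
\[
\big\|T_*\,(\cS-\cS_J)[G(\eta^*)]\,T_*\big\|\prec\gamma^{1/8}/\eta_* .
\]
The first two terms thus contribute $O_\prec(\gamma^{1/8}n^{1+9\delta})$.

Finally, $\|\nabla F\|_1\prec n^{1+8\delta}$ and $n^{-1/2}\le\gamma$. Integrating~\eqref{interp} over a time $t$, we obtain
\[
\big|\E F(X(1))-\E F(X(1-t))\big|\le\gamma^{1/16}\,n^{28\delta+o(1)}\le N^{-\kappa/16+56\delta+o(1)}\longrightarrow0 .
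\]

The linear statistics of $X(1)$ and $X(1-t)$ therefore have the same limit in law, for every test function $f$. Proposition~\ref{div} identifies this limit. Since $\sigma\to1/2$, we have $\sqrt{n\sigma}/\gamma^2=(1+o(1))\,N/(\sqrt2\gamma)$, and Theorem~\ref{main} follows.\qed

\section{Conclusions and open problems}\label{sec:concl}

We have shown that one weak random jump operator produces random matrix statistics in the spectrum of a Lindblad operator, whatever the level statistics of the Hamiltonian. The three Gaussian ensembles of class A, AI$^\dag$ and AII$^\dag$ all occur, and time reversal decides between them. In the representation~\eqref{Xi}, the class enters through a hard edge process with $\beta=2,1,4$ and through the symmetry of one Gaussian matrix.

Several questions remain. The most important is that of a rate $\gamma$ independent of $N$, where the resonant shell no longer provides a small parameter. For $\gamma\ll N^{-1/2}$ the band is narrower than the level spacing of $H$, and (H1) fails. Does the result persist down to $\gamma\sim1/N$? A non-unitary jump operator makes the analogue of $D$ non-normal, so that new input is needed at the start of the flow. Our theorem is a statement of convergence in law and does not address moments. It also leaves open the statistics near the real axis and at the edge of the band. At the edge we expect the three classes distinguished in~\cite{AAKP}.

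\end{document}
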